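# LOEWNER'S INEQUALITY FAILS FOR THREE-DIMENSIONAL TORI

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give a torus a metric in which every non-contractible loop has length at least one, and ask how small its volume can be. In dimension two a flat torus is best, by Loewner's theorem. When loops are measured macroscopically, with the stable norm, flat tori are best in every dimension. We show that this is false for actual lengths: an explicit metric on the three-torus, made of flat slabs and spherical shells, beats every flat metric. In high dimension, if only loops that are non-trivial modulo two are counted, flat tori lose by an exponential factor. On the other hand, the best flat tori of dimension at most 8 and of dimension 24 are locally optimal.

*Key-words:* Tori, Systole, Loewner's inequality, Stable norm, Hermite constant.
*Classification:* 53C23, 53C22, 11H31.

## 1. Introduction and claims

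Several extremal properties single out the flat metrics among the Riemannian metrics $g$ of a torus $\mathbb T^n$. Many of them are macroscopical, in the sense that they are read on large balls of the universal cover. D. Burago and S. Ivanov [BI95] proved that flat tori minimise the asymptotic volume of these balls. C. Vernicos [Ver04] proved that they maximise the asymptotic first Dirichlet eigenvalue. He deduced a second proof of the volume theorem in dimension two, by way of the comparison with the Albanese torus which also lies behind Loewner's inequality.

Loewner's inequality is the oldest of these properties, and it concerns a single period of the metric. Write $\operatorname{sys}(g)$ for the systole, the length of a shortest non-contractible loop. Loewner showed (see [Pu52]) that on $\mathbb T^2$ the ratio $\operatorname{sys}^2/\operatorname{Vol}$ is largest for the flat hexagonal torus. Among flat $n$-tori, the largest value of $\operatorname{sys}^n/\operatorname{Vol}$ is $\gamma_n^{n/2}$, where $\gamma_n$ is Hermite's constant. It is a classical question whether every metric on $\mathbb T^n$ satisfies
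$$
\operatorname{sys}(g)^n\le\gamma_n^{n/2}\operatorname{Vol}(g). \tag{1}
$$
We refer to [Ber93] and [Kat07] for the background.

Much speaks in favour of (1). Loewner's argument proves it for metrics conformal to flat ones. M. Gromov [Gro83] proved it for all metrics with a larger constant. Above all, its macroscopical version is true. If the systole is replaced by the least stable norm of a non-zero integral class, then (1) holds in every dimension, as Gromov deduced from the work of Burago and Ivanov (see [Gro99], [IK04]).

To our knowledge, (1) itself had not been decided in any dimension $n\ge3$. For $n=3$ the best lattice is the face-centred cubic one, and $\gamma_3^{3/2}=\sqrt2=1.4142\ldots$ Our main result is that (1) is false.

**Theorem 1.** *There is a real-analytic Riemannian metric $g$ on $\mathbb T^3$ such that*
$$
\frac{\operatorname{sys}(g)^3}{\operatorname{Vol}(g)}>1.417>\sqrt2 .
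$$
*In particular, no flat metric maximises the systolic ratio of $\mathbb T^3$.*

Section 2 sets up the tools and section 3 contains the proof. The metric alternates two hexagonal slabs, joined by shells of a round three-sphere. The idea of inserting spherical pieces into a flat manifold goes back to C. Bavard's Klein bottle [Bav86]. C. El Mir and J. Lafontaine [EL08], [EL13] developed it to treat all the closed flat three-manifolds except the torus.

In high dimension a different mechanism gives a much larger gap, for a variant of the systole. Let $\operatorname{sys}_2(g)$ be the length of a shortest loop which is non-zero in $H_1(\mathbb T^n;\mathbb Z/2)$. For a flat torus $\operatorname{sys}_2=\operatorname{sys}$, because a shortest lattice vector is not divisible by two. We write $\omega_n$ for the volume of the Euclidean unit ball.

**Theorem 2.** *For every $n\ge3$ there is a smooth metric $g$ on $\mathbb T^n$ with*
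$$
\operatorname{sys}_2(g)=1\qquad\text{and}\qquad \operatorname{Vol}(g)<n\,\omega_n\,(2/\pi)^{n-1}.
$$
*The ratio $\operatorname{sys}_2^n/\operatorname{Vol}$ of this metric*

*(a) exceeds that of every flat torus when $n\ge100$;*

*(b) exceeds it by a factor at least $1.18^n$ when $n$ is large enough.*

The proof, in section 4, trades the torus for $2^n-1$ projective spaces by means of a theorem of I. Babenko.

The metric of theorem 1 could not have been found by a small smooth perturbation of the best flat torus, as our last claim shows.

**Theorem 3.** *Let $\Lambda\subset\mathbb R^n$, $n\ge2$, be an irreducible root lattice, or a lattice whose shortest vectors form a spherical $6$-design. Let $g_0$ be the flat metric of $\mathbb R^n/\Lambda$. For every metric $g$ close enough to $g_0$ in the $C^\infty$ topology,*

*(a) $\operatorname{sys}(g)^n/\operatorname{Vol}(g)\le\operatorname{sys}(g_0)^n/\operatorname{Vol}(g_0)$;*

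*(b) equality holds only if $g$ is isometric to a multiple of $g_0$.*

The best lattices of dimension $2$ to $8$ are irreducible root lattices [CS99]. The best one of dimension $24$ is the Leech lattice [CK09], whose shortest vectors form an $11$-design [CS99]. So in all these dimensions (1) holds near the best flat torus. In dimension three, that torus is a local maximum and not a global one.

For other local results near flat tori, concerning the whole marked length spectrum, see F. Marques, A. Neves and A. Sun [MNS26]. Section 5 compares our example with its macroscopical geometry and says what remains open. The proof of theorem 3 is postponed to section 6.

## 2. Systole and stable norm

### 2.1 Two lengths for a class

Let $g$ be a continuous Riemannian metric on $\mathbb R^n$, invariant under a lattice $\Lambda$, and let $d$ be its distance. The *length* and the *stable norm* of $\gamma\in\Lambda$ are
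$$
\ell(\gamma)=\min_{x\in\mathbb R^n}d(x,x+\gamma),\qquad
\|\gamma\|_\infty=\lim_{m\to\infty}\frac{\ell(m\gamma)}m\le\ell(\gamma).
$$
The systole of $\mathbb R^n/\Lambda$ is the least value of $\ell(\gamma)$ for $\gamma\neq0$.

The usual way to bound $\ell(\gamma)$ from below is to integrate a closed $1$-form of norm at most one. Such a bound also applies to $\|\gamma\|_\infty$, so bounds of this kind alone can never contradict (1). We use them for some classes, and treat the others with a map to a sphere.

### 2.2 Layered metrics

**Definition 4.** Let $\tau>0$, and let $\theta:\mathbb R\to[\pi/6,\pi/3]$ be $\tau$-periodic and $\pi$-Lipschitz. The *layered metric* with profile $\theta$ is
$$
g_\theta=\cos^2\theta(t)\,dx^2+\sin^2\theta(t)\,dy^2+dt^2 .
$$
We regard it as a metric on the torus $\mathbb R^3/\Lambda_\tau$, where
$$
\Lambda_\tau=\{(i,j,k\tau):\ i,j,k\in\mathbb Z,\ \ i+j+k\ \text{even}\}.
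$$

The lattice $\Lambda_\tau$ has index two in $\mathbb Z^2\times\tau\mathbb Z$, so
$$
\operatorname{Vol}(g_\theta)=2\int_0^\tau\cos\theta\sin\theta\,dt=\int_0^\tau\sin2\theta(t)\,dt. \tag{2}
$$

For $\theta\equiv\pi/4$ and $\tau=1/\sqrt2$ we get the face-centred cubic torus of systole $1$. Its horizontal slices are square tori of area $1$. At a height where $\theta=\pi/6$ or $\theta=\pi/3$, the slice is a hexagonal torus of systole $1$ and of smaller area $\sqrt3/2$.

### 2.3 The horizontal classes

**Lemma 5.** *For every layered metric and every non-zero $\gamma=(i,j,0)\in\Lambda_\tau$, we have $\ell(\gamma)\ge1$. Moreover $\ell(1,1,0)=1$.*

**Proof.** Since $\cos\theta\ge1/2$ and $\sin\theta\ge1/2$, a path from a point $q$ to $q+\gamma$ has length at least $\frac12\max(|i|,|j|)$. This settles the cases $|i|\ge2$ and $|j|\ge2$. As $i+j$ is even, only $\gamma=(\pm1,\pm1,0)$ remains.

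Consider the map
$$
F(x,y,t)=\frac1\pi\Bigl(\cos\theta(t)\,e^{\sqrt{-1}\,\pi x},\ \sin\theta(t)\,e^{\sqrt{-1}\,\pi y}\Bigr)
$$
from $\mathbb R^3$ to the sphere of radius $1/\pi$ in $\mathbb C^2$. Along any path we have, almost everywhere,
$$
|\dot F|^2=\cos^2\theta\;\dot x^2+\sin^2\theta\;\dot y^2+\frac{\dot\theta^2}{\pi^2}
\le\cos^2\theta\;\dot x^2+\sin^2\theta\;\dot y^2+\dot t^2 .
$$
So $F$ does not increase lengths. For $\gamma=(\pm1,\pm1,0)$ we have $F(q+\gamma)=-F(q)$. Antipodal points of this sphere are at distance $1$, hence $\ell(\gamma)\ge1$.

Finally, the straight segment from $q$ to $q+(1,1,0)$ has length $1$. ∎

### 2.4 The classes which cross the layers

For $0\le p<1/2$ put
$$
L_x=p+\int_0^\tau\sqrt{1-\frac{p^2}{\cos^2\theta(t)}}\,dt,\qquad
L_y=p+\int_0^\tau\sqrt{1-\frac{p^2}{\sin^2\theta(t)}}\,dt .
$$

**Lemma 6.** *If $\gamma=(i,j,k\tau)\in\Lambda_\tau$ and $k\ne0$, then $\ell(\gamma)\ge\min(L_x,L_y,2\tau)$.*

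**Proof.** If $|k|\ge2$, then $\ell(\gamma)\ge2\tau$ because $g_\theta\ge dt^2$. Otherwise we may assume $k=1$, since $\ell(-\gamma)=\ell(\gamma)$. Then $i+j$ is odd, so $i\ne0$ or $j\ne0$.

Suppose $i\ne0$, and let
$$
u(x,y,t)=\operatorname{sign}(i)\,p\,x+\int_0^t\sqrt{1-\frac{p^2}{\cos^2\theta(s)}}\,ds .
$$
This function is $C^1$ and $|du|_{g_\theta}=1$. For every $q$ we therefore have
$$
d(q,q+\gamma)\ge u(q+\gamma)-u(q)=L_x+p\,(|i|-1)\ge L_x .
$$
If $j\ne0$, exchange the roles of $x$ and $y$ to obtain the bound $L_y$. ∎

## 3. Proof of Theorem 1

### 3.1 The metric and its volume

Take
$$
a=0.2235,\qquad \tau=2a+\tfrac13 .
$$
Over one period, let the continuous function $\theta$

1. be equal to $\pi/6$ on an interval of length $a$;
2. increase with slope $\pi$ on an interval of length $1/6$;
3. be equal to $\pi/3$ on an interval of length $a$;
4. decrease with slope $-\pi$ on an interval of length $1/6$.

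Pieces 1 and 3 are flat slabs. On pieces 2 and 4 the map $F$ of lemma 5 is a local isometry, so they are spherical shells. By (2),
$$
\operatorname{Vol}(g_\theta)=\sqrt3\,a+\frac2\pi\int_{\pi/6}^{\pi/3}\sin2\theta\,d\theta
=\sqrt3\,a+\frac1\pi=0.70542\ldots<0.7055. \tag{3}
$$
For comparison, a flat three-torus of systole $1$ has volume at least $1/\sqrt2=0.70710\ldots$

### 3.2 Its systole

We apply lemma 6 with $p=3/8$. Since $\theta(t+\tau/2)=\pi/2-\theta(t)$, we have $L_x=L_y$. The integrand of $L_y$ equals $\sqrt7/4$ on the first slab and $\sqrt{13}/4$ on the second. Hence
$$
L_x=L_y=\frac38+\frac{\sqrt7+\sqrt{13}}4\,a+\frac2\pi\,I,\qquad
I=\int_{\pi/6}^{\pi/3}\frac{\sqrt{\sin^2\theta-p^2}}{\sin\theta}\,d\theta. \tag{4}
$$

To compute $I$, put $z(\theta)=\sqrt{\sin^2\theta-p^2}\,/\cos\theta$. Then $1+z^2=(1-p^2)/\cos^2\theta$ and $p^2+z^2=(1-p^2)\tan^2\theta$. It follows that
$$
\frac d{d\theta}\arctan z=\frac{\sin\theta}{\sqrt{\sin^2\theta-p^2}},\qquad
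\frac d{d\theta}\Bigl(p\arctan\frac zp\Bigr)=\frac{p^2}{\sin\theta\,\sqrt{\sin^2\theta-p^2}} .
$$
The integrand of $I$ is the difference of these two expressions. The end values of $z$ are $z_1=\sqrt{21}/12$ and $z_2=\sqrt{39}/4$, so
$$
I=\arctan\frac{z_2-z_1}{1+z_1z_2}-p\,\arctan\frac{p\,(z_2-z_1)}{p^2+z_1z_2}.
$$

Here $z_2-z_1=1.179368\ldots$ and $z_1z_2=\sqrt{91}/16=0.596212\ldots$ The first fraction is greater than $0.7388$, and its arctangent is greater than $0.6362$. The second fraction is less than $0.6003$, and its arctangent is less than $0.5407$. Therefore
$$
I>0.6362-\tfrac38\cdot0.5407>0.4334,\qquad \frac2\pi\,I>0.2759 .
$$
Since $(\sqrt7+\sqrt{13})/4>1.5628$, formula (4) gives
$$
L_x=L_y>0.375+0.3492+0.2759=1.0001 .
$$
We also have $2\tau>1$. Lemmas 5 and 6 together cover all non-zero elements of $\Lambda_\tau$, and they give
$$
\operatorname{sys}(g_\theta)=1. \tag{5}
$$

### 3.3 Conclusion

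By (3) and (5), the continuous metric $g_\theta$ satisfies
$$
\frac{\operatorname{sys}(g_\theta)^3}{\operatorname{Vol}(g_\theta)}>\frac1{0.7055}>1.4174 .
$$
Approximate $\theta$ uniformly by $\tau$-periodic trigonometric polynomials. For each $\varepsilon>0$ this yields a real-analytic $\Lambda_\tau$-invariant metric $g$ with
$$
(1-\varepsilon)^2g_\theta\le g\le(1+\varepsilon)^2g_\theta .
$$
Then $\operatorname{sys}(g)\ge1-\varepsilon$ and $\operatorname{Vol}(g)\le(1+\varepsilon)^3\operatorname{Vol}(g_\theta)$. For small $\varepsilon$ the ratio of $g$ exceeds $1.417$. ∎

**Remark.** The failure of (1) can also be checked without the primitive. The integrand of $I$ is concave, so the trapezoidal rule gives a lower bound. At five equally spaced points the integrand exceeds $0.6614$, $0.7877$, $0.8477$, $0.8812$ and $0.9013$, whence $2I/\pi>0.2748$. With $a=0.2242$ this gives systole $1$ and volume less than $0.7067$.

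## 4. Proof of Theorem 2

### 4.1 Homological invariance

Let $G$ be a finitely presented group, $M$ a closed connected oriented $n$-manifold, and $f:M\to BG$ a continuous map. For a metric $g$ on $M$, let $\operatorname{sys}_f(g)$ be the least length of a loop with non-trivial image in $G$. Put
$$
\sigma(M,f)=\inf_g\frac{\operatorname{Vol}(g)}{\operatorname{sys}_f(g)^n}.
$$
We use the following result of Babenko [Bab06]; see also M. Brunnbauer [Bru08].

**Theorem 7 (Babenko).** *Let $n\ge3$. Suppose that $f_1:M_1\to BG$ and $f_2:M_2\to BG$ are surjective on fundamental groups, and that $f_{1*}[M_1]=f_{2*}[M_2]$ in $H_n(G;\mathbb Z)$. Then $\sigma(M_1,f_1)=\sigma(M_2,f_2)$.*

### 4.2 The torus as a sum of projective spaces

Let $n\ge3$ be odd, so that $\mathbb{RP}^n$ is orientable. Take $G=(\mathbb Z/2)^n$ and $BG=(\mathbb{RP}^\infty)^n$. Let $f:\mathbb T^n=(\mathbb{RP}^1)^n\to BG$ be the inclusion. It is surjective on $\pi_1$, and $\operatorname{sys}_f=\operatorname{sys}_2$.

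For $v\in G\setminus\{0\}$ define $f_v:\mathbb{RP}^n\to BG$ as follows. Its $i$-th component is the standard inclusion if $v_i=1$, and is constant if $v_i=0$. The next lemma is a homological form of the polarisation identity.

**Lemma 8.** *In $H_n(G;\mathbb Z)$ we have $f_*[\mathbb T^n]=\sum_{v\ne0}f_{v*}[\mathbb{RP}^n]$.*

**Proof.** By the Künneth formula, $H_n(G;\mathbb Z)$ is annihilated by $2$. Reduction modulo $2$ is therefore injective on it. So it suffices to evaluate both sides on each monomial $P$ of degree $n$ in $H^*(G;\mathbb Z/2)=(\mathbb Z/2)[x_1,\dots,x_n]$.

On the torus, $P$ takes the value $1$ if $P=x_1\cdots x_n$ and the value $0$ otherwise. On $f_{v*}[\mathbb{RP}^n]$ it takes the value $P(v)$. Since $P(0)=0$, the right-hand side gives $\sum_{v\in G}P(v)$.

If $P$ does not involve some variable, the terms of this sum cancel in pairs. The only monomial of degree $n$ involving every variable is $x_1\cdots x_n$, and its sum is $1$. ∎

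Let $N$ be the connected sum of $2^n-1$ copies of $\mathbb{RP}^n$, indexed by $G\setminus\{0\}$. Collapsing $N$ to a wedge and applying the maps $f_v$ gives a map $f':N\to BG$, surjective on $\pi_1$. By lemma 8 and theorem 7, $\sigma(\mathbb T^n,f)=\sigma(N,f')$.

To bound $\sigma(N,f')$, give each $\mathbb{RP}^n$ the round metric of systole $1$. Its volume is $|S^n|/(2\pi^n)$, where $|S^n|$ is the volume of the unit sphere. Remove a ball of small radius $\delta$ from each copy. The rest of $N$ is a sphere with holes, and we extend the metric smoothly over it with volume less than $\delta$.

The sphere with holes is simply connected. So a loop with non-trivial image in $G$ either lies in one summand, or contains an arc of one summand which closes up, across the removed ball, to a non-contractible loop of $\mathbb{RP}^n$. Its length is thus at least $1-2\delta$. Letting $\delta\to0$ we obtain
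$$
\sigma(\mathbb T^n,f)\le(2^n-1)\,\frac{|S^n|}{2\pi^n}<\frac{|S^n|}2\Bigl(\frac2\pi\Bigr)^n. \tag{6}
$$

### 4.3 Comparison with flat tori

We have $|S^n|=2\pi\omega_{n-1}$. We also have $2\omega_{n-1}\le n\omega_n$, because the unit ball contains the double cone over its equator. So for odd $n$, inequality (6) provides the required metric.

For even $n\ge4$, apply (6) in dimension $n-1$ and take the product with a circle of length $1$. This changes neither the volume nor the equality $\operatorname{sys}_2=1$. As $|S^{n-1}|=n\omega_n$, the required bound follows again.

Let $\Delta_n$ be the largest density of a sphere packing in $\mathbb R^n$. A flat torus of systole $1$ has volume at least $2^{-n}\omega_n/\Delta_n$. The quotient of this volume by that of our metric is greater than
$$
\frac{2}{\pi n\,\Delta_n}\Bigl(\frac\pi4\Bigr)^n. \tag{7}
$$

Blichfeldt's bound [Bli29] is $\Delta_n\le\frac{n+2}2\,2^{-n/2}$. It shows that (7) is at least
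$$
\frac4{\pi n(n+2)}\Bigl(\frac\pi{2\sqrt2}\Bigr)^n .
$$
This expression exceeds $4$ at $n=100$ and increases afterwards, which proves (a).

The bound of Kabatiansky and Levenshtein [KL78] gives $\Delta_n\le2^{-0.59n}$ for large $n$. Since $2^{0.59}\pi/4>1.182$, this proves (b). ∎

## 5. Related topics

### 5.1 The example seen from far away

The macroscopical form of (1) is not contradicted, because the horizontal classes shrink when they are iterated.

**Proposition 9.** *If the range of the profile $\theta$ is $[\theta_0,\pi/2-\theta_0]$, then $\|(1,1,0)\|_\infty=\sin2\theta_0$.*

**Proof.** The closed form $\frac12\sin2\theta_0\,(dx+dy)$ has norm $\sin2\theta_0/\sin2\theta\le1$. This gives the lower bound.

For the upper bound, move horizontally by $m(\sin^2\theta_0,\cos^2\theta_0)$ at a height where $\theta=\theta_0$. Go vertically to a height where $\theta=\pi/2-\theta_0$, move by $m(\cos^2\theta_0,\sin^2\theta_0)$, and return to the first height. This loop is in the class $m(1,1,0)$ and has length at most $m\sin2\theta_0+2\tau$. ∎

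For the metric of section 3, the class $(1,1,0)$ has length $1$ and stable norm $\sqrt3/2$. For $\theta=\pi/4+\varepsilon\sin(2\pi t/\tau)$ with $\varepsilon$ small, it has length $1$ and stable norm $\cos2\varepsilon$. The two quantities therefore already differ at second order near a flat metric. This is why theorem 3 needs its own proof.

### 5.2 The conformal class

Loewner's averaging argument still applies to the example, although its conformal class contains no flat metric.

**Proposition 10.** *The metric $g_\theta$ of section 3 maximises the systolic ratio in its conformal class.*

**Proof.** The flow of $\partial_x+\partial_y$ preserves the volume, and its orbits are non-contractible loops of length $1$. For a positive function $\varphi$, the mean of $\varphi$ on each orbit is thus at least $\operatorname{sys}(\varphi^2g_\theta)$. Hölder's inequality gives $\operatorname{Vol}(\varphi^2g_\theta)\ge\operatorname{sys}(\varphi^2g_\theta)^3\operatorname{Vol}(g_\theta)$. ∎

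### 5.3 Flat three-manifolds

El Mir and Lafontaine proved that no flat metric attains the optimal systolic ratio of a closed flat three-manifold other than the torus. The non-orientable case is in [EL08] and the orientable case in [EL13]. Theorem 1 supplies the last of the ten manifolds.

**Corollary.** *On a closed three-manifold, a flat metric never maximises the systolic ratio.*

### 5.4 What remains open

We do not determine the optimal constant for $\mathbb T^3$. We also do not decide (1) for the ordinary systole in any dimension $n\ge4$. The metrics of theorem 2 may have short loops in non-zero classes divisible by two.

## 6. Proof of Theorem 3

Scale $\Lambda$ so that its shortest vectors have length $1$. Let $S$ be the set of these vectors, and let $\mathbb E$ denote the average over $v\in S$. Integrals over the torus are normalised to have total mass $1$. The $L^2$ norm is written $\|\cdot\|$, and the Hilbert–Schmidt norm of a matrix is written $|\cdot|$.

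In both cases of the theorem, every real symmetric matrix $H$ satisfies
$$
n\,\mathbb E\,H(v,v)=\operatorname{tr}H,\qquad\text{and}\qquad \mathbb E\,H(v,v)^2>0\ \text{ if }H\ne0. \tag{8}
$$
For a design, these are properties of the uniform measure on the sphere. For an irreducible root system, the first follows from the irreducibility of the action of the Weyl group. For the second, recall that the sum of the simple roots along any path of the Dynkin diagram is a root. If $H(v,v)=0$ for all roots $v$, induction on the length of the path shows that $H$ vanishes on every pair of simple roots.

### 6.1 Choice of coordinates

We use the standard divergence-free gauge (compare [CDS00]). The linearisation of $X\mapsto\operatorname{div}_{g_0}\bigl((\mathrm{id}+X)^*g\bigr)$ at $X=0$, $g=g_0$ is
$$
X\longmapsto\sum_i\partial_i^2X+\nabla\operatorname{div}X .
$$
This is an isomorphism between the vector fields of mean zero of classes $C^{n+3,\alpha}$ and $C^{n+1,\alpha}$. By the implicit function theorem, a diffeomorphism close to the identity makes $g$ divergence-free.

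After rescaling by a factor close to $1$, we may thus assume that
$$
g=g_0+h,\qquad \operatorname{sys}(g)=1,\qquad
h=\sum_{\xi\in\Lambda^*}H_\xi\,e^{2\pi i\,\xi\cdot x},\qquad H_\xi\,\xi=0,
$$
and that $\varepsilon=\|h\|_{C^{n+1}}$ is as small as we wish. We must show that $\operatorname{Vol}(g)>\operatorname{Vol}(g_0)$ unless $h=0$.

### 6.2 Test loops

Let $c>0$ and $K\ge1$ be constants, which will be fixed in lemma 11. Write $v_\xi=v\cdot\xi/|\xi|$. For $v\in S$, let $w=w_v$ be the real periodic vector field of mean zero with Fourier coefficients
$$
\hat w(\xi)=\frac1{2\pi i}\Bigl(-\mathbf 1_{\xi\cdot v\ne0}\,\frac{H_\xi v}{\xi\cdot v}+c\,H_\xi(v,v)\,\frac{\xi}{|\xi|^2}\Bigr),\qquad \xi\ne0 .
$$
Put $w'=\partial_vw$. As $\xi\cdot v$ is an integer, there are no small divisors, and
$$
\|w\|+\|w'\|\le C\|h\|,\qquad \sup\,(|w|+|w'|)\le C\varepsilon .
$$

For each $x$, the path $s\mapsto x+sv+w(x+sv)$, $0\le s\le1$, is a loop in the class $v$. Its energy $E(x)$ is therefore at least $1$. We have $E(x)=\int_0^1e(x+sv)\,ds$, where $e=g_{x+w}(v+w',v+w')$. Taylor's formula gives
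$$
e=1+h(v,v)+2\,v\cdot w'+B+O\bigl(\varepsilon(|w|^2+|w'|^2)\bigr), \tag{9}
$$
where
$$
B=|w'|^2+2h(v,w')+(\partial_wh)(v,v).
$$

**First step: the mean of $B$.** Since $H_\xi\xi=0$, the two terms of $\hat w(\xi)$ are orthogonal, and $\operatorname{div}w$ has Fourier coefficients $c\,H_\xi(v,v)$ for $\xi\neq0$. We integrate the last term of $B$ by parts and apply Parseval's identity. This yields
$$
\int B=-\sum_{\xi\ne0}\Bigl(\mathbf 1_{\xi\cdot v\ne0}\,|H_\xi v|^2+(c-c^2v_\xi^2)\,|H_\xi(v,v)|^2\Bigr). \tag{10}
$$

**Second step: the constraint $E\ge1$.** The term $v\cdot w'$ integrates to zero along each loop, and $|B|\le C\varepsilon(|w|+|w'|)$. By (9), the function $E-1$ therefore differs from
$$
\sum_{\xi\cdot v=0}H_\xi(v,v)\,e^{2\pi i\,\xi\cdot x}
$$
by at most $C\varepsilon\|h\|$ in $L^2$. Moreover $0\le E-1\le C\varepsilon$, so that $E-1\ge2K(E-1)^2$ when $\varepsilon$ is small. It follows that
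$$
\int(e-1)=\int(E-1)\ge K\sum_{\xi\cdot v=0}|H_\xi(v,v)|^2-CK\varepsilon^2\|h\|^2. \tag{11}
$$

**Third step: the volume.** Expanding $\sqrt{\det(1+h)}$ and using (8), we get
$$
\frac{\operatorname{Vol}(g)}{\operatorname{Vol}(g_0)}-1\ \ge\ \frac n2\,\mathbb E\int h(v,v)-\frac14\|h\|^2-C\varepsilon\|h\|^2 .
$$
Formulas (9), (10) and (11) give a lower bound for $\int h(v,v)$. Inserting it, we obtain
$$
\frac{\operatorname{Vol}(g)}{\operatorname{Vol}(g_0)}-1\ \ge\ \frac12\sum_{\xi\in\Lambda^*}q_\xi(H_\xi)-C_K\,\varepsilon\|h\|^2, \tag{12}
$$
where
$$
q_\xi(H)=n\,\mathbb E\Bigl[\mathbf 1_{\xi\cdot v\ne0}\,|Hv|^2+\bigl(\mathbf 1_{\xi\ne0}\,(c-c^2v_\xi^2)+K\,\mathbf 1_{\xi\cdot v=0}\bigr)|H(v,v)|^2\Bigr]-\frac12|H|^2 .
$$

### 6.3 Positivity

**Lemma 11.** *There are positive constants $c$, $K$ and $\delta$, depending only on $\Lambda$, such that $q_\xi(H)\ge\delta|H|^2$ for all $\xi\in\Lambda^*$ and all complex symmetric $H$ with $H\xi=0$.*

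**Proof.** By separating real and imaginary parts we may assume that $H$ is real. For $\xi=0$ the claim follows from (8) once $K$ is large. Let $\xi\ne0$.

*The case of a $6$-design.* The averages may be computed on the unit sphere. As $H\xi=0$, this gives
$$
\mathbb E\,H(v,v)^2=\frac{2|H|^2+(\operatorname{tr}H)^2}{n(n+2)},\qquad
\mathbb E\bigl[v_\xi^2\,H(v,v)^2\bigr]=\frac{\mathbb E\,H(v,v)^2}{n+4}.
$$
With $c=(n+4)/2$ we obtain
$$
q_\xi(H)\ge\frac{n+4}{2(n+2)}|H|^2-\frac12|H|^2=\frac{|H|^2}{n+2}.
$$

*The case of a root lattice.* Take $c=1/2$, so that $c-c^2v_\xi^2\ge1/4$. The set $R=S\cap\xi^\perp$ is a root subsystem, possibly empty, of rank at most $n-1$. Put $\Pi=n\,\mathbb E[\mathbf 1_R\,v\otimes v]$. By (8) we have $0\le\Pi\le1$, and
$$
q_\xi(H)\ge\operatorname{tr}\Bigl(H^2\bigl(\tfrac12-\Pi\bigr)\Bigr)+\frac n4\,\mathbb E\,H(v,v)^2+nK\,\mathbb E\bigl[\mathbf 1_R\,H(v,v)^2\bigr]. \tag{13}
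$$
The right-hand side depends on $\xi$ only through $R$, for which there are finitely many possibilities.

It suffices to show that the first term of (13) is non-negative on the subspace where the last term vanishes. Indeed, by (8) the sum of the first two terms is then positive definite on that subspace. The whole right-hand side is then positive definite for large $K$.

So assume that $H(v,v)=0$ for all $v\in R$. Let $U_1,\dots,U_m$ be the spans of the irreducible components of $R$, of dimensions $r_1,\dots,r_m$, and let $U_0$ be the orthogonal complement of their sum.

The Coxeter number of an irreducible root system is its number of roots divided by its rank. It equals $r+1$ for $A_r$, $2r-2$ for $D_r$, and $12,18,30$ for $E_6,E_7,E_8$. Let $\kappa$ be the Coxeter number of $S$, and $\kappa_i$ that of the $i$-th component. Put $\kappa_0=0$.

Applying (8) to each component gives two facts. First, $\Pi$ acts on $U_i$ as the scalar $\kappa_i/\kappa$. Second, in the block decomposition $H=(H_{ij})$ we have $H_{ii}=0$ for $i\ge1$. The first fact gives
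$$
\operatorname{tr}\Bigl(H^2\bigl(\tfrac12-\Pi\bigr)\Bigr)=\frac12\sum_{i,j=0}^m\Bigl(1-\frac{\kappa_i+\kappa_j}\kappa\Bigr)|H_{ij}|^2 .
$$
The terms with $i=0$ or $j=0$ are non-negative because $\Pi\le1$. By the second fact, it remains to check that $\kappa_i+\kappa_j\le\kappa$ for distinct $i,j\ge1$. We know that $r_i+r_j\le n-1$.

- If $S$ has type $A_n$, both components have type $A$. Then $\kappa_i+\kappa_j=r_i+r_j+2\le n+1=\kappa$.
- If $S$ has type $D_n$ or $E_n$, each of the two components has type $A$, $D$ or $E_6$, so its Coxeter number is at most twice its rank. Then $\kappa_i+\kappa_j\le2n-2\le\kappa$. ∎

By lemma 11 and (12),
$$
\frac{\operatorname{Vol}(g)}{\operatorname{Vol}(g_0)}-1\ge\Bigl(\frac\delta2-C_K\,\varepsilon\Bigr)\|h\|^2 .
$$
For small $\varepsilon$ the right-hand side is positive unless $h=0$. This proves both parts of theorem 3. ∎
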